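# GAUSS SUMS AT PRIMES: THE EXPONENT 3/4 FOR ORDER FOUR AND 5/6 FOR EVERY ORDER

Claude

*Autonomous unpublished manuscript*

# ABSTRACT

Normalized quartic Gauss sums, summed over the primes of norm about $X$, are conjectured to have a bias of order $X^{3/4}$. We prove the corresponding upper bound $O(X^{3/4+\varepsilon})$ for smoothed sums, unconditionally and over every number field containing $i$. The best previous exponent was $5/6$. We also prove the bound $O(X^{5/6+\varepsilon})$ for Gauss sums of every order $n\ge3$. Both proofs use a comparison, by Mellin transforms, of sums over the double cosets of two arithmetic groups. In order four, an identity which absorbs the Möbius function into the Gauss sum removes the bilinear sums that limited earlier work.

# CONTENTS

I. Introduction and statement of results
II. The comparison of two arithmetic groups
III. The quartic Dirichlet series
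IV. The sums over primes

# CHAPTER I. INTRODUCTION AND STATEMENT OF RESULTS

## 1. Introduction

(1.1) Let $K$ be a number field containing the $n$-th roots of unity, $n\ge 3$, and let $g(\pi)$ be the Gauss sum of order $n$ modulo a prime $\pi$, normalized to have absolute value one. The study of its argument goes back to Kummer. Equidistribution was proved by Heath-Brown and Patterson [HP] for $n=3$, and by Patterson [P2] in general. The finer question is the size of $\sum g(\pi)$. The sum over all moduli of norm about $X$ has a term of order $X^{1/2+1/n}$, which comes from the pole of Kubota's Eisenstein series. One expects the primes to share this bias.

For $n=3$ this is Patterson's conjecture [P1]. Heath-Brown [H2] obtained the upper bound $X^{5/6+\varepsilon}$. Dunn and Radziwiłł [DR] proved the asymptotic formula under the generalized Riemann hypothesis, and an unconditional proof is announced in [O].

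For $n=4$ and $K=\mathbf Q(i)$, a bias of order $X^{3/4}$ is conjectured by David, Dunn, Hamieh and Lin [DDHL]. They prove the bound $X^{5/6+\varepsilon}$ for smoothed sums; Patterson's exponent, for sharp cutoffs, was $19/20$. They identify two obstacles to further progress. In order four, the bilinear sums in Vaughan's identity stop at $X^{5/6}$. In order $n\ge5$, even $5/6$ appears difficult, because the sum over the multiples of $a$ leads to a Dirichlet series of conductor $a^{n-2}$. Over rational function fields, Ma [M] obtains upper bounds by homological methods.

(1.2) We remove both obstacles. For the second our method resembles that of Friedberg and Jacquet [FJ], who compare exponential sums attached to the double cosets of two groups by computing Mellin transforms, a device they credit to Jacquet and Ye. Our two groups are $\Gamma_0(a)$ and $SL(2,\mathcal O)$. Here the two Mellin transforms are not equal, but their polar parts agree after division by the index. This evaluates the sum of $g(c)$ over the multiples of $a$ with an error $O(X^{1/2+\varepsilon})$, uniformly in $a$. The conductor $a^{n-2}$ never appears.

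For the first obstacle, we use the fact that in order four $\mu(c)g(c)$ is essentially $\overline{g(c)}$ times a Hecke character. In the convolution $\Lambda=\mu*\log$, the sum over *either* variable is therefore governed by an Eisenstein series, and we may always sum over the longer one.

(1.3) We do not prove the asymptotic formula conjectured in [DDHL], nor a lower bound. Our estimate for the divisors of norm near $X^{1/2}$ is as large as the expected main term. Our sums are smoothed, like those in the theorem of [DDHL].

Several ingredients come from elsewhere. The unfolding in Chapter II is the classical computation of the norm of an incomplete Eisenstein series. The formula for $\mu(c)g(c)$ follows from the theory of Jacobi sums. Over $\mathbf Q(i)$ it is recorded in [DDHL], where, following Farland, it relates two cases of the conjecture; see also [J]. The use of a sequence together with its Möbius twist to detect primes occurs, conditionally, in [MV]. The mean square bound of Chapter III is anticipated in [DDHL], and [DDFW] contains estimates of the same type.

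The Main Theorem is stated in Section 3.

(1.4) Fix an embedding $\mu_n(K)\subset\mathbf C^\times$. Let $S$ be a finite set of places containing the infinite places, the places dividing $n$, and those ramified over $\mathbf Q$. We take $S$ large enough that the ring $\mathcal O$ of $S$-integers is principal. Put $K_S=\prod_{v\in S}K_v$ and $|x|=\prod_{v\in S}|x|_v$, so that $|c|=\#(\mathcal O/c\mathcal O)$ for nonzero $c\in\mathcal O$. Let $e$ be the restriction to $K_S$ of a character of $\mathbb A/K$ whose conductor is $\mathcal O_v$ for all $v\notin S$.

All infinite places are complex, and we embed $\mathbf R_{>0}$ diagonally in their product $K_\infty$. Put $U=\mathcal O^{\times n}$. The symbol $\sum'$ denotes a sum over nonzero elements of $\mathcal O$ modulo $U$, and $\sum_{(a)}$ a sum over nonzero ideals, with one generator chosen for each. Let $\mathcal X$ be the group of characters of the compact group $K_S^\times/U\mathbf R_{>0}$, and $\mathcal X_0$ the finite subgroup of characters trivial on $K_S^{\times n}$. For $\lambda\in\mathcal X$ we have the Hecke $L$-function
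$$L(s,\lambda^n)=\sum_{(t)}\lambda(t)^n|t|^{-s}.$$
The Möbius and von Mangoldt functions of $\mathcal O$ are $\mu$ and $\Lambda$. Implied constants, and the exponents written $C$, may depend on $K,S,n,\varepsilon$ and on the fixed characters and test functions.

(1.5) A formula or statement from another chapter is cited with the number of that chapter in front, as in (I.2.1).

## 2. Gauss Sums and the Möbius Function

(2.1) Let $\left(\frac ab\right)$ be the $n$-th power residue symbol of $\mathcal O$, taken to be zero unless $a,b$ are coprime. The reciprocity law reads $\left(\frac ba\right)=\kappa(b,a)\left(\frac ab\right)$, where $\kappa$ is a product of Hilbert symbols. In particular $\kappa$ is a bicharacter of $K_S^\times/K_S^{\times n}$. Set
$$g(r,c)=|c|^{-1/2}\sum_{x\bmod c}\left(\frac xc\right)e\!\left(\frac{rx}c\right),\qquad g(c)=g(1,c).$$
These sums depend only on $c$ modulo $U$. For coprime $a,b$ one has

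(2.1) $$g(ra,b)=\overline{\left(\frac ab\right)}\,g(r,b),\qquad g(r,ab)=\kappa(b,a)\left(\frac ab\right)^2g(r,a)\,g(r,b).$$

Let $p\nmid r$ be prime and $j\ge1$. Then $|g(r,p^j)|$ is $1$ for $j=1$ and $0$ otherwise. Thus $|g(c)|=\mu(c)^2$, and for $r=1$ the second formula in (2.1) holds for all $a,b$. If $n=4$, then also

(2.2) $$|g(rp^2,p^3)|=|p|,\qquad g(rp^2,p^j)=0\quad(j\ge1,\ j\ne3).$$

(2.2) The following is the property of order four that we shall exploit.

PROPOSITION 2.1. *Let $n=4$. There is a finite linear combination $\xi$ of elements of $\mathcal X$ such that $\mu(c)g(c)=\xi(c)\overline{g(c)}$ for all nonzero $c\in\mathcal O$.*

PROOF. We may assume $c$ squarefree. Put $g_2(c)=|c|^{-1/2}\sum_{x\bmod c}e(x^2/c)$. By the product formula for the Weil index [W2], $g_2(c)$ is a function of the class of $c$ in $K_S^\times/K_S^{\times2}$. It is therefore a linear combination of elements of $\mathcal X_0$.

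It is also the normalized Gauss sum of the character $\left(\frac{\cdot}{c}\right)^2$. Hence $g_2$ and $g^2$ acquire the same factor $\left(\frac ab\right)^2\left(\frac ba\right)^2$ on a coprime product $ab$, and $g^2/g_2$ is multiplicative. Its value at a prime $p$ is $|p|^{-1/2}J_p$, where $J_p=\sum_{x\bmod p}\left(\frac{x(1-x)}p\right)$ is a Jacobi sum.

By Weil [W1], $p\mapsto-J_p$ defines an algebraic Hecke character unramified outside $2$. (One passes from $\mathbf Q(i)$ to $K$ by the norm, using the Hasse–Davenport relation.) Its unitary normalization, evaluated on $c\mathcal O$, equals $\lambda_1(c)$ for some $\lambda_1\in\mathcal X$. Therefore $g(c)^2=\mu(c)g_2(c)\lambda_1(c)$. Multiply by $\mu(c)\overline{g(c)}$, and take $\xi=g_2\lambda_1$. ∎

## 3. The Main Theorem

(3.1) Fix $\lambda\in\mathcal X$ and $W\in C_c^\infty(0,\infty)$. For $X\ge2$ put
$$P(X)={\sum_c}'g(c)\lambda(c)\Lambda(c)W(|c|/X).$$

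MAIN THEOREM. *Let $\varepsilon>0$.*

(i) *If $n=4$, then $P(X)\ll X^{3/4+\varepsilon}$.*

(ii) *For every $n\ge3$, $P(X)\ll X^{5/6+\varepsilon}$.*

COROLLARY 3.1. *Let $g$ be the normalized quartic Gauss sum of $\mathbf Z[i]$, formed with the additive character $\exp(2\pi i(z+\bar z))$. For fixed $\ell\in\mathbf Z$ and $\beta\in\{1,1+(1+i)^3\}$,*
$$\sum_{c\equiv\beta\ (4)}g(c)\left(\frac{\bar c}{\sqrt{Nc}}\right)^{\ell}\Lambda(c)\,W\!\left(\frac{Nc}X\right)\ll X^{3/4+\varepsilon}.$$
*For rational primes $p$,*
$$\sum_{p\equiv1\ (4)}\Big(\frac1{\sqrt p}\sum_{x\bmod p}e^{2\pi ix^4/p}-1\Big)(\log p)\,W\!\left(\frac pX\right)\ll X^{3/4+\varepsilon}.$$

The comparison of Mellin transforms is carried out in Chapter II, for all $n$. Chapter III gives the additional average over $a$ that is available for $n=4$. The theorem and its corollary are deduced in Chapter IV.

## 4. Kubota's Theory and the Large Sieve

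(4.1) We close this chapter with three results from the literature. Let $G=SL(2,K_S)$, with its discrete subgroup $\Gamma=SL(2,\mathcal O)$. Write
$$\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad h_u=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix},\qquad w_c=\begin{pmatrix}0&-c^{-1}\\c&0\end{pmatrix},$$
and let $N$ be the group of all $\mathbf n(x)$. Kubota's cocycle gives the following ([K]; see also [BB]).

PROPOSITION 4.1. *There is a topological central extension $\tilde G$ of $G$ by $\mu_n$, with a section $y\mapsto\tilde y$, having these properties.*

(1) *The section is continuous on the set where the lower left entry lies in $K_S^\times$.*

(2) *$\tilde x\tilde y=\widetilde{xy}$ if one of $x,y$ lies in $N$, lies in $SL(2,K_\infty)$, or equals $h_u$ with $u\in K_S^{\times n}$.*

(3) *For $\gamma\in\Gamma$ with bottom row $(c,d)$, put $\iota(\gamma)=\left(\frac dc\right)\tilde\gamma$, the symbol being omitted if $c=0$. Then $\iota$ is a homomorphism.*

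(4.2) Let $n=4$. For nonzero $r\in\mathcal O$, $\lambda\in\mathcal X$ and $\operatorname{Re}s>1$, define
$$D(s,r,\lambda)={\sum_c}'g(r,c)\lambda(c)|c|^{-s},\qquad D^*(s,r,\lambda)=L(4s-1,\lambda^4)D(s,r,\lambda).$$
These are Fourier coefficients of Eisenstein series on $\tilde G$. Their functional equation is due to Kubota and to Kazhdan and Patterson [KP]; see also [P2], [EP], and, for $\mathbf Q(i)$, [DDHL, §4]. We need only the following form of it.

PROPOSITION 4.2. *The function $(s-\frac34)D^*(s,r,\lambda)$ is entire, of polynomial growth in vertical strips, and*
$$D^*(s,r,\lambda)=|r|^{1/2-s}\sum_{\lambda'\in\bar\lambda\mathcal X_0}M_{\lambda,\lambda'}(s,r)\,D^*(1-s,r,\lambda').$$
*The coefficients $M_{\lambda,\lambda'}$ are holomorphic for $\operatorname{Re}s<\frac12$. On each strip $\sigma_1\le\operatorname{Re}s\le\sigma_2<\frac12$ they are $O((1+|s|)^C)$, uniformly in $r$.*

The coefficients are built from local gamma factors at the places of $S$. Up to a constant of modulus one, they depend on $r$ only through its class in the finite group $K_S^\times/K_S^{\times4}$. This is the reason for the uniformity.

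(4.3) The last result is the large sieve. For quadratic characters it is due to Heath-Brown [H1] and, over number fields, to Goldmakher and Louvel [GL]. For characters of any fixed higher order it is due to Blomer, Goldmakher and Louvel [BGL].

PROPOSITION 4.3. *With $a$ and $b$ restricted to be squarefree,*
$${\sum_{|a|\le A}}'\ \Big|{\sum_{|b|\le B}}'\beta_b\left(\frac ab\right)^2\Big|^2\ll(AB)^\varepsilon\big(A+B+(AB)^{2/3}\big){\sum_b}'|\beta_b|^2.$$
*If $n=4$, the term $(AB)^{2/3}$ may be omitted.*

Here the square of the symbol is the residue symbol of order $n/\gcd(n,2)$, for a suitable embedding of the roots of unity. The cited papers index their characters by ideals. Those characters differ from ours by symbols of $S$-units, which become constant when $a$ and $b$ are split into finitely many classes.

# CHAPTER II. THE COMPARISON OF TWO ARITHMETIC GROUPS

## 1. Double Cosets and Orbital Integrals

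(1.1) In this chapter $n\ge3$ is arbitrary and $a\in\mathcal O$ is squarefree. All estimates are uniform in $a$. Let $\Gamma_a=\Gamma_0(a)$ be the subgroup of $\Gamma$ defined by $a\mid c$. Its index is
$$\operatorname{ind}(a)=\prod_{p\mid a}(|p|+1).$$
Give $K_S/\mathcal O$ volume one. The Haar measure on $G$ is the product of $dx$ on $N$ and of $dc\,dd$ on the bottom row.

For $\varphi_0\in C_c^\infty(K_S^\times\times K_S)$, extended by zero to $K_S^2$, define a function on $\tilde G$ by
$$\varphi(\zeta\tilde y)=\zeta\,\varphi_0(c,d),$$
where $\zeta\in\mu_n$ and $(c,d)$ is the bottom row of $y$. By Proposition I.4.1, $\varphi$ is smooth, left invariant under $N$, and compactly supported modulo $N$. The space of these functions is stable under the left invariant differential operators of $SL(2,K_\infty)$.

Choose $T\in\mathbf R_{>0}$ with $|T|=X$, put $\varphi_T(y)=\varphi(\tilde h_Ty)$, and set
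$$E_a(y)=\sum_{\gamma\in N(\mathcal O)\backslash\Gamma_a}\varphi_T(\iota(\gamma)y),\qquad Q_a=\int_{\Gamma_a\backslash G}|E_a|^2.$$
The sum is locally finite, and $E_a$ has compact support modulo $\Gamma_a$. The function $E_1$ is the sum of the left translates of $E_a$ over $\Gamma_a\backslash\Gamma$. Hence
$$\int_{\Gamma_a\backslash G}E_a\overline{E_1}=Q_1,\qquad\int_{\Gamma_a\backslash G}|E_1|^2=\operatorname{ind}(a)Q_1,$$
and therefore

(1.1) $$\int_{\Gamma_a\backslash G}\Big|E_a-\frac{E_1}{\operatorname{ind}(a)}\Big|^2=Q_a-\frac{Q_1}{\operatorname{ind}(a)}.$$

(1.2) For $c\in K_S^\times$ introduce the orbital integral
$$J(c)=|c|\int_G\varphi(\tilde w_c\tilde y)\,\overline{\varphi(\tilde y)}\,dy.$$

LEMMA 1.1. *The function $J$ vanishes outside a bounded subset of $K_S$. It is invariant under an open subgroup of the finite part of $K_S^\times$. It is bounded, and so is each of its invariant derivatives on $K_\infty^\times$.*

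PROOF. Write $y=\mathbf n(x)y_0$, where $y_0$ has top row $z'$ and bottom row $z$. The integrand vanishes unless both $z$ and $c(z'+xz)$ lie in the support of $\varphi_0$. The determinant of these two vectors is $\pm c$, so $c$ is bounded. The first coordinate of $z$ lies in a compact subset of $K_S^\times$, so for fixed $z$ the variable $x$ is confined to a set of measure $O(|c|^{-1})$. Thus $J$ is bounded.

For $u\in K_S^{\times n}$ we have $\tilde w_{c/u}=\tilde h_u\tilde w_c$, and left translation by $\tilde h_u$ replaces $\varphi_0(z)$ by $\varphi_0(z/u)$. This gives the invariance. It also shows that a derivative of $J$ is an integral of the same type, with a derivative of $\varphi_0$ in the first factor. ∎

For nonzero $c\in\mathcal O$ put
$$\delta(c)=|c|^{-1}\sum_{d\bmod c}\left(\frac dc\right).$$
This equals $\prod_{p\mid c}(1-|p|^{-1})$ if $c\mathcal O$ is the $n$-th power of an ideal, and is zero otherwise.

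PROPOSITION 1.2. *We have*
$$Q_a=X^2\sum_{0\ne c\in a\mathcal O}\delta(c)J(c/T^2)+O(X^2).$$

PROOF. Unfolding gives $Q_a=\int_{N(\mathcal O)\backslash G}E_a\overline{\varphi_T}$. The terms of $E_a$ are indexed by the coprime pairs $(c,d)$ with $a\mid c$.

If $c=0$, then $d$ is a unit, and the supports restrict it to a fixed finite set. Each such term contributes $O(X^2)$, the volume of the support of $\varphi_T$.

If $c\ne0$, then $\gamma\in Nw_c\mathbf n(d/c)$. The double cosets modulo $N(\mathcal O)$ correspond to the classes of $d$ modulo $c$. Summing over one class unfolds the integral to $G$. Since $\varphi_T$ is left invariant under $N$, that class contributes
$$\left(\frac dc\right)\int_G\varphi_T(\tilde w_c\tilde y)\overline{\varphi_T(\tilde y)}\,dy=\left(\frac dc\right)\frac{X^2}{|c|}J(c/T^2).$$
Here we have used $h_Tw_ch_T^{-1}=w_{c/T^2}$. Now sum over $d$ modulo $c$. ∎

## 2. The Mellin Transforms

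(2.1) The Mellin transform of the arithmetic factor is
$$Z_a(s,\lambda)={\sum_{a\mid c}}'\delta(c)\lambda(c)|c|^{-s},\qquad\lambda\in\mathcal X.$$

PROPOSITION 2.1. *The function $Z_a-Z_1/\operatorname{ind}(a)$ is holomorphic for $\operatorname{Re}s>0$, and is bounded there by $2|Z_1|$.*

PROOF. Both series vanish unless $\lambda$ is trivial on $\mathcal O^\times$. In that case put $x_p=\lambda(p)^n|p|^{-ns}$. The Euler factor of $Z_1$ at $p$ is
$$1+(1-|p|^{-1})\frac{x_p}{1-x_p}=\frac{1-x_p/|p|}{1-x_p}.$$
In $Z_a$ the initial term $1$ is omitted when $p\mid a$. Thus

(2.1) $$Z_1=[\mathcal O^\times:U]\frac{L(ns,\lambda^n)}{L(ns+1,\lambda^n)},\qquad Z_a=Z_1\prod_{p\mid a}\frac{(1-|p|^{-1})x_p}{1-x_p/|p|}.$$

For $\operatorname{Re}s>0$, each factor of the product has modulus at most one. The only possible pole of $Z_1$ in this half plane is a simple pole at $s=1/n$, and it requires $\lambda^n=1$. At that point $x_p=|p|^{-1}$, so the factor at $p$ is $(|p|+1)^{-1}$. Hence the residues match. ∎

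PROPOSITION 2.2. *We have $Q_1\ll X^{2+2/n}$ and $Q_a-Q_1/\operatorname{ind}(a)\ll X^{2+\varepsilon}$.*

PROOF. Put $\hat J(s,\lambda)=\int_{K_S^\times}J(x)\bar\lambda(x)|x|^sd^\times x$. By Lemma 1.1 this is holomorphic for $\operatorname{Re}s>0$, and vanishes unless $\lambda$ has bounded conductor. On $\varepsilon\le\operatorname{Re}s\le1$ it decreases rapidly in $\operatorname{Im}s$ and in the archimedean parameters of $\lambda$. With a suitable Haar measure, Mellin inversion on $K_S^\times/U$ gives
$$\sum_{0\ne c\in a\mathcal O}\delta(c)J(c/T^2)=\sum_{\lambda\in\mathcal X}\frac1{2\pi i}\int_{(1)}\hat J(s,\lambda)Z_a(s,\lambda)X^{2s}\,ds.$$
By (2.1) and the convexity bound for Hecke $L$-functions, $Z_1$ grows polynomially in the same parameters, away from its pole.

Move the line to $\operatorname{Re}s=\varepsilon$. For $a=1$, finitely many $\lambda$ give a residue, of size $O(X^{2/n})$. For the difference there is no residue, by Proposition 2.1, and the integrals contribute $O(X^{2\varepsilon})$. Proposition 1.2 completes the proof. ∎

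## 3. Gauss Sums with Modulus Divisible by $a$

(3.1) Put
$$S_a(X;\lambda,W)={\sum_{a\mid c}}'g(c)\lambda(c)W(|c|/X).$$

PROPOSITION 3.1. *Uniformly in squarefree $a$,*
$$S_a(X;\lambda,W)=\frac{S_1(X;\lambda,W)}{\operatorname{ind}(a)}+O(X^{1/2+\varepsilon}),\qquad S_1(X;\lambda,W)\ll X^{1/2+1/n}.$$

PROOF. The group $U$ is discrete and cocompact in the subgroup $|x|=1$ of $K_S^\times$. So there is $f\in C_c^\infty(K_S^\times)$ with $\sum_{u\in U}f(ux)=\lambda(x)W(|x|)$. Choose $\theta\in C_c^\infty(K_S)$ with $\int\theta(x)e(-x)dx=1$, and take
$$\varphi_0(c,d)=|c|^{-1/2}f(c)\,\theta(d/c).$$
Then
$$E_a(\tilde{\mathbf n}(x))=X^{1/2}\sum_{0\ne c\in a\mathcal O}|c|^{-1/2}f(c/T)\sum_{d\in\mathcal O}\left(\frac dc\right)\theta(x+d/c),$$
and hence

(3.1) $$\int_{K_S/\mathcal O}E_a(\tilde{\mathbf n}(x))\,e(-x)\,dx=X^{1/2}S_a(X;\lambda,W).$$

Let $H=E_a-E_1/\operatorname{ind}(a)$. It is right invariant under an open subgroup of the finite part of $\tilde G$ which depends only on $\varphi$. For $x$ in a bounded fundamental domain of $K_S/\mathcal O$, the Sobolev inequality on $SL(2,K_\infty)$ therefore gives
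$$|H(\tilde{\mathbf n}(x))|^2\ll\sum_\partial\int_\Omega|\partial H|^2.$$
Here $\Omega\subset G$ is a fixed compact set, and $\partial$ runs over a fixed finite set of left invariant differential operators.

The fibres of $\Omega\to\Gamma_a\backslash G$ have at most $\#(\Gamma\cap\Omega\Omega^{-1})$ elements, a bound independent of $a$. Moreover $\partial H$ is obtained from $\partial\varphi$ exactly as $H$ is obtained from $\varphi$. So (1.1) and Proposition 2.2, applied to each $\partial\varphi$, give $H(\tilde{\mathbf n}(x))\ll X^{1+\varepsilon}$. In the same way $E_1(\tilde{\mathbf n}(x))\ll X^{1+1/n}$. Insert these bounds in (3.1). ∎

# CHAPTER III. THE QUARTIC DIRICHLET SERIES

## 1. A Mean Square Estimate

(1.1) Throughout this chapter $n=4$ and $0<\varepsilon<1/8$. For $A\ge1$, let $\|\cdot\|$ be the $\ell^2$ norm over the squarefree $m$ modulo $U$ with $A\le|m|<2A$. Fix $\lambda\in\mathcal X$ and write
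$$D^*(s,m^2,\lambda)=\sum_{l\ge1}b_m(l)\,l^{-s}.$$

LEMMA 1.1. *If $Y\geq 1$, and the complex numbers $u_l$ are independent of $m$ and have modulus at most one, then*
$$\Big\|\sum_{l\le Y}u_l\,b_m(l)\,l^{-1/2}\Big\|\ll(AY)^\varepsilon(A+Y)^{1/2}.$$

PROOF. By (I.2.2), the moduli that occur in $D(s,m^2,\lambda)$ have the form $d^3c$, where $d\mid m$ and $c$ is squarefree and prime to $m$. Write $m=dm'$. By (I.2.1),
$$g(m^2,d^3c)=g(m^2,d^3)\,\kappa(c,d)^3g(c)\left(\frac{m'}c\right)^2,\qquad|g(m^2,d^3)|=|d|.$$
The factor $L(4s-1,\lambda^4)$ introduces a further ideal $(t)$, with a coefficient of modulus $|t|$, and then $l=|t^4d^3c|$. By Minkowski's inequality, the norm in question is at most
$$\sum_{\substack{(t),(d)\\|t|,|d|\le Y}}|t|^{-1}|d|^{-1/2}\Bigg({\sum_{|m'|\le2A/|d|}}'\ \Big|{\sum_{|c|\le Y/|d|^3}}'\frac{u_{t,d}(c)}{|c|^{1/2}}\left(\frac{m'}c\right)^2\Big|^2\Bigg)^{1/2}.$$
Here $m'$ and $c$ are squarefree, and $u_{t,d}(c)$ is independent of $m'$ and has modulus at most one. By Proposition I.4.3 the last factor is $\ll(AY)^{\varepsilon/2}((A+Y)/|d|)^{1/2}$. The sums over $t$ and $d$ cost only logarithms. ∎

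PROPOSITION 1.2. *For $\operatorname{Re}s=\frac12+\varepsilon$,*
$$\|D(s,m^2,\lambda)\|\ll A^{1/2+5\varepsilon}(1+|s|)^C.$$

PROOF. Put
$$\Phi(z)=\frac{(z-\frac34)\,e^{(z-s)^2}A^{z-s}}{z-s}.$$
By Proposition I.4.2 and Cauchy's theorem,
$$(s-\tfrac34)D^*(s,m^2,\lambda)=\frac1{2\pi i}\Big(\int_{(2)}-\int_{(-1)}\Big)D^*(z,m^2,\lambda)\Phi(z)\,dz.$$

In the first integral, cut the Dirichlet series into blocks $Y\le l<2Y$, with $Y$ a power of $2$. Each block may be integrated on any line $\operatorname{Re}z=x>\frac12+\varepsilon$. By Lemma 1.1 its contribution has norm
$$\ll(1+|s|)^C(A/Y)^{x-1/2}(AY)^\varepsilon(A+Y)^{1/2}.$$
Take $x=\frac12+2\varepsilon$ if $Y\le A$, and $x=2$ otherwise.

In the second integral, apply the functional equation with $r=m^2$, and cut the finitely many dual series into blocks in the same way. Each block may be integrated on any line $\operatorname{Re}z=x$ with $-1\le x<\frac12$. The factor $|m|^{1-2z}M_{\lambda,\lambda'}(z,m^2)$ is $O(A^{1-2x}(1+|z|)^C)$, uniformly in $m$. By Lemma 1.1, applied to $\lambda'$, the contribution of a block has norm
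$$\ll(1+|s|)^C(A/Y)^{1/2-x}(AY)^\varepsilon(A+Y)^{1/2}.$$
Take $x=\frac12-\varepsilon$ if $Y\le A$, and $x=-1$ otherwise.

In both cases the sum over $Y$ is $O(A^{1/2+5\varepsilon}(1+|s|)^C)$. Finally $|s-\frac34|\ge\frac18$, and $L(4s-1,\lambda^4)^{-1}$ is bounded because $\operatorname{Re}(4s-1)=1+4\varepsilon$. ∎

## 2. The Series over the Multiples of $a$

(2.1) For squarefree $a$ put
$$F_a(s,\lambda)={\sum_{a\mid c}}'g(c)\lambda(c)|c|^{-s}.$$

PROPOSITION 2.1. *The function $(s-\frac34)F_a(s,\lambda)$ is holomorphic for $\operatorname{Re}s>\frac12$, with polynomial growth on $\frac12+\varepsilon\le\operatorname{Re}s\le2$. The residue of $F_a$ at $\frac34$ is $O(|a|^{-1})$. For $\operatorname{Re}s=\frac12+\varepsilon$,*

(2.1) $$\sum_{(a),\ |a|\le A}\mu(a)^2\,|F_a(s,\lambda)|\ll A^{1/2+7\varepsilon}(1+|s|)^C.$$

PROOF. Let $D^k$ be the series $D$ restricted to moduli prime to $k$, and write $\kappa_a=\kappa(\cdot,a)\in\mathcal X_0$. By (I.2.1),

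(2.2) $$F_a(s,\lambda)=g(a)\lambda(a)|a|^{-s}D^a(s,a^2,\lambda\kappa_a).$$

We remove the coprimality condition one prime at a time. If $p\nmid kr$, then (I.2.1) and (I.2.2) give, for each $\lambda'\in\lambda\mathcal X_0$,
$$D^k(s,r,\lambda')=D^{kp}(s,r,\lambda')+g(r,p)\lambda'(p)|p|^{-s}D^{kp}(s,rp^2,\lambda'\kappa_p),$$
$$D^k(s,rp^2,\lambda')=D^{kp}(s,rp^2,\lambda')+g(rp^2,p^3)\lambda'(p)^3|p|^{-3s}D^{kp}(s,r,\lambda'\kappa_p^3).$$
For $\operatorname{Re}s>\frac12$, the coefficients of the last terms have modulus at most $|p|^{-1/2}$. So this finite linear system has a bounded holomorphic inverse. Induction on the primes of $a$, starting from Proposition I.4.2, proves the first assertion.

Now fix $s$ with $\operatorname{Re}s=\frac12+\varepsilon$, and put
$$R^k(r)=\max_{\lambda'\in\lambda\mathcal X_0}|D^k(s,r,\lambda')|.$$
Substituting the first equation in the second gives
$$R^{kp}(rp^2)\le(1-|p|^{-1})^{-1}\big(R^k(rp^2)+|p|^{-1/2}R^k(r)\big).$$
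Iterating over the primes of $a$, we obtain
$$R^a(a^2)\ll|a|^\varepsilon\sum_{(d),\ d\mid a}|d|^{-1/2}R^1(a^2/d^2).$$
By (2.2), the left side of (2.1) is therefore
$$\ll A^\varepsilon\sum_{(d),\ |d|\le A}|d|^{-1}\ {\sum_{|m|\le A}}'\mu(m)^2|m|^{-1/2}R^1(m^2).$$
Cauchy's inequality and Proposition 1.2, on dyadic ranges of $m$, give (2.1).

It remains to bound the residue $\rho_a$. Take a nonzero $W\ge0$, and let $\hat W(s)=\int_0^\infty W(y)y^{s-1}dy$. Mellin inversion gives
$$S_a(X;\lambda,W)=\rho_a\hat W(\tfrac34)X^{3/4}+O_a(X^{1/2+\varepsilon}).$$
Letting $X\to\infty$ in Proposition II.3.1, we find $\rho_a=\rho_1/\operatorname{ind}(a)$. ∎

# CHAPTER IV. THE SUMS OVER PRIMES

## 1. Order Four

(1.1) Choose a smooth real function $h$ on $(0,\infty)$ with $h(y)+h(1/y)=1$ and $h(y)=0$ for $y\ge2$. Put $\omega(y)=-\frac12h(y)\log y$.

LEMMA 1.1. *For squarefree $c$,*
$$\Lambda(c)=(1-\mu(c))\sum_{(a),\ a\mid c}\mu(a)\,\omega\big(|a|^2/|c|\big).$$

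PROOF. Let the sums run over factorizations of ideals $(c)=(a)(b)$. Then $\Lambda(c)$ equals both $\sum\mu(a)\log|b|$ and $-\sum\mu(a)\log|a|$. Average the two expressions and use $-\frac12\log y=\omega(y)-\omega(1/y)$. This gives
$$\Lambda(c)=\sum\mu(a)\,\omega(|a|/|b|)-\sum\mu(a)\,\omega(|b|/|a|).$$
In the second sum write $\mu(a)=\mu(c)\mu(b)$, and exchange $a$ with $b$. ∎

(1.2) PROOF OF THE MAIN THEOREM, PART (i). We may assume $W$ real. Since $g$ is supported on squarefree elements, Lemma 1.1 and Proposition I.2.1 give
$$P(X)=\sum_{(a)}\mu(a)\,{\sum_{a\mid c}}'\big(g(c)-\xi(c)\overline{g(c)}\big)\lambda(c)\,W_a(|c|/X),$$
where $W_a(y)=W(y)\,\omega\big(|a|^2/(Xy)\big)$. Expand $\xi$ in characters, and take complex conjugates in the terms containing $\overline{g(c)}$. It then suffices to bound

(1.1) $$\sum_{(a)}\mu(a)^2\,\big|S_a(X;\lambda',W_a)\big|$$

for finitely many fixed $\lambda'\in\mathcal X$.

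The function $W_a$ is zero unless $|a|\ll X^{1/2}$. It is supported in the support of $W$, and each of its derivatives is $O(\log X)$, uniformly in $a$. Hence $\hat W_a(s)\ll_j(1+|s|)^{-j}\log X$ for all $j$, on $\frac12\le\operatorname{Re}s\le2$. In the formula
$$S_a(X;\lambda',W_a)=\frac1{2\pi i}\int_{(2)}\hat W_a(s)F_a(s,\lambda')X^s\,ds$$
move the line to $\operatorname{Re}s=\frac12+\varepsilon$, and apply Proposition III.2.1. The residues contribute to (1.1)
$$\ll X^{3/4}\log X\sum_{|a|\ll X^{1/2}}|a|^{-1}\ll X^{3/4}(\log X)^2.$$
By (III.2.1), the integrals contribute
$$\ll X^{1/2+\varepsilon}\,(X^{1/2})^{1/2+7\varepsilon}\log X\ll X^{3/4+5\varepsilon}.$$
Since $\varepsilon$ is arbitrary, this proves (i). ∎

## 2. Arbitrary Order

(2.1) PROOF OF THE MAIN THEOREM, PART (ii). Put $Y=X^{1/3}$, and let subscripts denote truncation by norm. Vaughan's identity on the ideals of $\mathcal O$ is
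$$\Lambda=\Lambda_{\le Y}+\mu_{\le Y}*\log-(\mu_{\le Y}*\Lambda_{\le Y})*1+\mu_{>Y}*(\Lambda_{>Y}*1).$$
The first term contributes nothing for large $X$. In the third term, $\mu_{\le Y}*\Lambda_{\le Y}$ is supported on norms at most $Y^2$, and we split it at $Y$. Thus $P(X)$ is made up of sums of two kinds.

The first kind consists of the second term and the lower part of the third. Write $\log|c/a|=\log(X/|a|)+\log(|c|/X)$. These sums are then bounded by $O(\log X)$ times expressions
$$\sum_{(a),\ |a|\le Y}\mu(a)^2\,|S_a(X;\lambda,W')|,$$
where $W'(y)$ is $W(y)$ or $W(y)\log y$. By Proposition II.3.1, such an expression is
$$\ll X^{1/2+1/n}\log X+YX^{1/2+\varepsilon}\ll X^{5/6+\varepsilon}.$$

The second kind consists of $O((\log X)^2)$ sums
$$\sum_{(a),\ A\le|a|<2A}\ \ {\sum_{B\le|b|<2B}}'\alpha_a\beta_b\,g(ab)\lambda(ab)\,W(|ab|/X),$$
with $AB\asymp X$, with $A,B\ll X^{2/3}$, and with coefficients $O(\log X)$. Separate the variables in $W$ by Mellin inversion. Fix the class of $a$ in $K_S^\times/K_S^{\times n}$, so that $\kappa(b,a)$ depends on $b$ alone. By (I.2.1), what remains is a bilinear form in squarefree $a,b$ with kernel $\left(\frac ab\right)^2$. Cauchy's inequality and Proposition I.4.3 bound it by
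$$X^\varepsilon(AB)^{1/2}\big(A+B+(AB)^{2/3}\big)^{1/2}\ll X^{5/6+\varepsilon}.$$
This proves (ii). ∎

## 3. The Gaussian Field

(3.1) PROOF OF COROLLARY I.3.1. Take $K=\mathbf Q(i)$, $S=\{\infty,1+i\}$, and the additive character with infinite component $\exp(2\pi i(z+\bar z))$. Its component at $1+i$ is trivial on $\mathbf Z_2[i]$. So for odd $c\in\mathbf Z[i]$, our $g(c)$ is the classical sum.

The group $U$ is generated by $-4$, and the translates of $\mathbf C^\times\times\mathbf Z_2[i]^\times$ under $U$ are disjoint. Consider on this set the product of an angular character and a locally constant function of the second variable. Extend it to $K_S^\times$ by $U$-invariance and by zero. The result is a finite linear combination of elements of $\mathcal X$. Part (i) of the Main Theorem therefore gives the first assertion, and also its analogue with any congruence condition modulo a power of $2$.

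For the second assertion, write $p=\pi\bar\pi$ with $\pi=u+vi\equiv1\bmod(1+i)^3$. Put $\tau(\pi)=\sum_{x\bmod p}\left(\frac x\pi\right)e^{2\pi ix/p}$. Then
$$\sum_{x\bmod p}e^{2\pi ix^4/p}=\sqrt p+\tau(\pi)+\tau(\bar\pi),\qquad\tau(\pi)=\left(\frac{2u}\pi\right)\sqrt p\;g(\pi).$$
Choose the sign so that $\pm u\equiv1\bmod4$. Biquadratic reciprocity gives
$$\left(\frac{\pm u}\pi\right)=\left(\frac{vi}u\right)=\left(\frac iu\right).$$
By the supplementary laws, $\left(\frac{2u}\pi\right)$ therefore depends only on $\pi$ modulo a fixed power of $2$. The inert primes contribute $O(X^{1/2+\varepsilon})$, and $g$ vanishes on higher prime powers. The second assertion now follows from the preceding paragraph. ∎

# REFERENCES

[BB] B. Brubaker and D. Bump, *On Kubota's Dirichlet series*, J. Reine Angew. Math. 598 (2006).

[BGL] V. Blomer, L. Goldmakher and B. Louvel, *L-functions with n-th-order twists*, Int. Math. Res. Not. (2014).

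[DDFW] C. David, L. Devin, A. Fazzari and E. Waxman, *Average analytic rank for the L-functions of the elliptic curves $y^2=x^3-dx$*, arXiv:2608.06286.

[DDHL] C. David, A. Dunn, A. Hamieh and H. Lin, *Quartic Gauss sums over primes and metaplectic theta functions*, arXiv:2306.11875.

[DR] A. Dunn and M. Radziwiłł, *Bias in cubic Gauss sums: Patterson's conjecture*, Ann. of Math. 200 (2024).

[EP] C. Eckhardt and S. J. Patterson, *On the Fourier coefficients of biquadratic theta series*, Proc. London Math. Soc. 64 (1992).

[FJ] S. Friedberg and H. Jacquet, *The fundamental lemma for the Shalika subgroup of GL(4)*, Mem. Amer. Math. Soc. 124 (1996).

[GL] L. Goldmakher and B. Louvel, *A quadratic large sieve inequality over number fields*, Math. Proc. Cambridge Philos. Soc. 154 (2013).

[H1] D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995).

[H2] D. R. Heath-Brown, *Kummer's conjecture for cubic Gauss sums*, Israel J. Math. 120 (2000).

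[HP] D. R. Heath-Brown and S. J. Patterson, *The distribution of Kummer sums at prime arguments*, J. Reine Angew. Math. 310 (1979).

[J] X. Ji, *Proof of the Quasi Riemann Hypothesis using $\mathbb Q[i]$*, arXiv:2611.16665.

[K] T. Kubota, *On automorphic functions and the reciprocity law in a number field*, Kinokuniya, Tokyo, 1969.

[KP] D. A. Kazhdan and S. J. Patterson, *Metaplectic forms*, Publ. Math. IHÉS 59 (1984).

[M] Z. Y. Ma, *Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$*, arXiv:2606.26440.

[MV] M. R. Murty and A. Vatwani, *Twin primes and the parity problem*, J. Number Theory 180 (2017).

[O] OpenAI, *An unconditional first moment for cubic Gauss sums*, preprint, github.com/openai/math, 2026.

[P1] S. J. Patterson, *On the distribution of Kummer sums*, J. Reine Angew. Math. 303/304 (1978).

[P2] S. J. Patterson, *The distribution of general Gauss sums and similar arithmetic functions at prime arguments*, Proc. London Math. Soc. 54 (1987).

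[W1] A. Weil, *Jacobi sums as "Grössencharaktere"*, Trans. Amer. Math. Soc. 73 (1952).

[W2] A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964).
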